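# On Serre's Problem Concerning Linear Systems of Conics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a linear system of plane conics over $\mathbb Q$ with $m$ parameters, no base point and absolutely irreducible determinant. We prove that the number of its members of height at most $B$ with a rational point has order $B^m/\sqrt{\ln B}$. In particular, Serre's upper bound is sharp for every net of conics with smooth discriminant curve.

## 1. Introduction

In 1990 J.-P. Serre [17] asked how many members of a family of conics have a rational point. We consider linear families. Let $Q_1,\dots,Q_m$ be linearly independent ternary quadratic forms with integral symmetric matrices $M_1,\dots,M_m$, and put
$$Q_t=\sum_i t_iQ_i,\qquad M(t)=\sum_i t_iM_i,\qquad F(t)=\det M(t).$$
Let $N(B)$ be the number of $t\in\mathbb Z^m$ with $|t|\le B$ and $F(t)\ne0$ for which the conic $Q_t=0$ has a rational point.

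Assume that the cubic form $F$ is absolutely irreducible, so that $3\le m\le6$. This holds for a general system with any such $m$. A prime $p$ divides $F(t)$ with probability about $1/p$, and in about half of these cases the conic should have no $p$-adic point. One therefore expects that
$$\frac{N(B)}{B^m}\asymp\prod_{p\le B}\Bigl(1-\frac1{2p}\Bigr)\asymp\frac1{\sqrt{\ln B}}.$$
Serre proved the upper bound and asked whether it is sharp. An affirmative answer is part of the conjecture of Loughran and Smeets [14].

The lower bound for the complete system, $m=6$, is due to Hooley [9]. Among systems whose determinant is not absolutely irreducible, the diagonal conics were treated by Hooley [8] and Guo [6], and pencils by Sofos [19]. Asymptotic formulas for the diagonal and the complete system are given in [13] and [5]. To my knowledge, the cases $m=3,4,5$ have remained open. We settle them.

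**Theorem 1.** *Let $3\le m\le5$. Suppose that $F$ is absolutely irreducible and that $Q_1,\dots,Q_m$ have no common zero in $\mathbb P^2(\mathbb C)$. Then*
$$N(B)\asymp\frac{B^m}{\sqrt{\ln B}}\qquad(B\to+\infty).$$

The second hypothesis excludes only a trivial case. If $(1:0:0)$ and $(0:1:0)$ were both common zeros, the entry $M(t)_{12}$ would divide $F$. So a common zero is unique, hence rational, and then every conic is soluble. Together with Hooley's theorem, Theorem 1 thus answers Serre's question for all linear systems with absolutely irreducible determinant.

The same proof gives the following.

**Theorem 2.** *Let $F$ be an absolutely irreducible ternary cubic form with integer coefficients, and let the integer $a$ be a non-square. The number of $t\in\mathbb Z^3$, $|t|\le B$, such that $F(t)$ is a non-zero norm from $\mathbb Q(\sqrt a)$ has order $B^3/\sqrt{\ln B}$.*

We determine only the order of magnitude. No asymptotic formula is claimed.

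The main case is $m=3$. The values of $F$ have size $B^3$, and Poisson summation gives level of distribution $B^{3/2-\varepsilon}$. This just misses what the half-dimensional sieve needs. As in Iwaniec's work on shifted primes [10], we sift almost to the square root and subtract the values with two large obstructing primes.

To bound the number of these values we need moduli beyond $B^{3/2}$. Following an idea of Hooley [7], we express the dual exponential sums through $L$-functions of hyperplane sections. For a plane cubic these sections define cubic fields, whose discriminants here have size about $B^3$. The convexity bound for their $L$-functions is exactly critical, so any subconvex bound suffices.

We use the following notation:

- $p$ is a prime, $|t|=\max|t_i|$, and $e(x)=e^{2\pi ix}$;
- $h^\perp$ is the hyperplane $\{t:h\cdot t=0\}$;
- a subset of $\mathbb F_p^m$ is *homogeneous* if it is stable under $\mathbb F_p^*$;
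- $\widehat f(h)=p^{-m}\sum_tf(t)e(h\cdot t/p)$ for a function $f$ on $\mathbb F_p^m$, and sets are identified with their indicator functions;
- $Z_p=\{t\in\mathbb F_p^m:F(t)=0\}$ and $\rho(p)=|Z_p|/p^m$, with $\rho$ extended multiplicatively to squarefree numbers;
- $\varepsilon>0$ is arbitrarily small and may change from line to line.

Implied constants may depend on $\varepsilon$ and on the given forms.

## 2. Auxiliary assertions

In the first lemma a finite set carries non-negative weights, and one subset is attached to each prime $p\nmid W$. For squarefree $d$ coprime to $W$, write $g(d)X+r_d$ for the weight of the intersection of the subsets with $p\mid d$. Here $g$ is multiplicative and $0\le g(p)<1$. Let $S(z)$ be the weight of the elements that lie in none of the subsets with $p<z$, and put
$$\Pi(z)=\prod_{p<z,\ p\nmid W}(1-g(p)).$$

**Lemma 1.** (a) *If $\Pi(u)/\Pi(v)\le K(\ln v/\ln u)^2$ for $2\le u\le v$, then*
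$$S(z)\ll_K X\Pi(z)+\sum_{d\le z}|r_d|.$$
(b) *Suppose that $\Pi(u)/\Pi(v)\le(\ln v/\ln u)^{1/2}(1+K/\ln u)$ for $2\le u\le v$. If $D=z^s$ and $1<s\le2$, then*
$$S(z)\ge X\Pi(z)\Bigl(c\sqrt{s-1}+O_K\bigl((\ln D)^{-1/6}\bigr)\Bigr)-\sum_{d\le D}|r_d|,$$
*where $c>0$ is absolute.*

See [4, Chapter 6] for (a), and [4, Theorem 11.13 and Chapter 14] for (b).

**Lemma 2.** *A smooth conic over $\mathbb Q$ without rational points has no points over at least two completions of $\mathbb Q$.*

This combines the Hasse–Minkowski theorem with Hilbert's reciprocity law [18, Chapters III, IV].

**Lemma 3** (Lang–Weil [12]). *An absolutely irreducible cubic form in $n\le5$ variables over $\mathbb F_p$ has $p^{n-2}+O(p^{n-5/2})$ projective zeros.*

**Lemma 4** (Katz–Laumon). *There is a non-zero polynomial $G\in\mathbb Z[h_1,\dots,h_m]$, depending only on $F$, such that $\widehat Z_p(h)\ll p^{-(m+1)/2}$ whenever $p\nmid G(h)$.*

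This is contained in [3, Theorem 1.1].

**Lemma 5** (Pila [16]). *A fixed irreducible affine variety of dimension $n$ and degree $d$ contains $O(H^{n-1+1/d+\varepsilon})$ integral points $h$ with $|h|\le H$.*

**Lemma 6** (Cohen [1]). *Let $f\in\mathbb Z[y,h_1,h_2,h_3]$ be cubic in $y$, with Galois group $S_3$ over $\mathbb Q(h_1,h_2,h_3)$. For all but $O(H^{5/2+\varepsilon})$ integral $h$ with $|h|\le H$, the polynomial $f(y,h)$ is a cubic with Galois group $S_3$.*

**Lemma 7.** *There is an absolute $\delta_0\in(0,\frac14)$ with the following property. Let $k$ be a non-normal cubic field of discriminant $d_k$, and let $\pi$ be the representation with $L(s,\pi)=\zeta_k(s)/\zeta(s)$. For every character $\psi$ modulo $W$, the function $L(s,\pi\otimes\psi)$ is entire and*
$$L(s,\pi\otimes\psi)\ll_W|s|\,|d_k|^{1/4-\delta_0}\qquad(\operatorname{Re}s\ge\tfrac12).$$

Indeed, $\pi$ is irreducible and dihedral, so it corresponds to a cusp form on $GL_2$ of conductor $|d_k|$. The bound follows from the theorem of Michel and Venkatesh [15, Theorem 1.1] and the Phragmén–Lindelöf principle. Bounds of this kind go back to Duke, Friedlander and Iwaniec [2].

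## 3. Basic assertions

Let $p$ be odd, and let $Q$ be a ternary quadratic form over $\mathbb F_p$. If $Q$ has rank two, put $\chi(Q)=1$ when it factors over $\mathbb F_p$ and $\chi(Q)=-1$ when it does not. For other ranks put $\chi(Q)=0$.

**Lemma 8.** *Let $\mathcal L$ be an $n$-dimensional space of ternary quadratic forms over $\mathbb F_p$ with no common zero in $\mathbb P^2(\mathbb F_p)$. Then*
$$\sum_{Q\in\mathbb P(\mathcal L)}\chi(Q)=\frac{p^{n-2}-p}{p-1}.$$

*Proof.* A non-zero form $Q$ has $p+1+p\chi(Q)$ projective zeros. Each point of the plane lies on $(p^{n-1}-1)/(p-1)$ conics of the system. Counting incidences in two ways gives
$$(p+1)\frac{p^n-1}{p-1}+p\sum_Q\chi(Q)=(p^2+p+1)\frac{p^{n-1}-1}{p-1},$$
which is the assertion. ∎

**Lemma 9.** *Assume the hypotheses of Theorem 1, with $m=4$ or $5$.*

(a) *The set of $t$ with $\operatorname{rank}M(t)\le1$ has codimension at least three.*

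(b) *There is a closed set $Y\subset\mathbb A^m$, defined over $\mathbb Q$, which has $O(H^{5/2+\varepsilon})$ integral points with $|h|\le H$ and the following property. If $h\notin Y$, then $F|_{h^\perp}$ is absolutely irreducible and the forms $Q_t$, $t\in h^\perp$, have no common zero.*

*Proof.* We work over $\mathbb C$. Let $V\subset\mathbb P^{m-1}$ be the hypersurface $F=0$. No projective line consists of forms of rank one, because the sum of two non-proportional squares has rank two.

(a) At a form of rank one the adjugate matrix vanishes, so $V$ is singular there. Suppose that these forms fill out a component of codimension two. A general plane section of $V$ is an irreducible cubic curve, which has at most one singular point. The component therefore has degree one. It is a linear space of dimension $m-3\ge1$, which is impossible.

(b) We first show that $V$ is not a cone. Suppose that $n\ne0$ is a vertex. Differentiating $F$ along $n$ gives
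$$\operatorname{tr}\bigl(\operatorname{adj}M(t)\cdot M(n)\bigr)=0$$
identically in $t$. If $M(t)$ has rank two and kernel spanned by $v$, its adjugate is a non-zero multiple of $vv^T$. Hence $Q_n(v)=0$.

So for every $v$ with $Q_n(v)\ne0$, the space $\{t:M(t)v=0\}$ consists of forms of rank at most one. Its dimension is at least $m-3$. For $m=5$ this gives a line of forms of rank one. For $m=4$ there are finitely many conics of rank one by (a), and their kernels cannot cover an open set of vectors $v$. Both cases are impossible.

Let $Y_1$ be the affine cone over the image of the morphism
$$\mathbb P^2\to\mathbb P^{m-1},\qquad x\mapsto(Q_1(x):\dots:Q_m(x)).$$
For $h\ne0$, the forms $Q_t$ with $t\in h^\perp$ have a common zero exactly when $h\in Y_1$. The variety $Y_1$ is irreducible, has dimension at most three and spans $\mathbb A^m$. Hence it is not linear.

Let $Y_2$ consist of $0$ and of those $h$ for which $F|_{h^\perp}$ has a linear factor. This is a closed cone. For non-zero $h\in Y_2$, the hyperplane $h^\perp$ contains a linear subspace $\Lambda\subset V$ of codimension two in $\mathbb P^{m-1}$.

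At most three such $\Lambda$ pass through a smooth point of $V$, since each is a component of the tangent hyperplane section. Only finitely many lie in the singular locus. As each $\Lambda$ has codimension one in $V$, they form a family of dimension at most one. Each lies in a pencil of hyperplanes, so $\dim Y_2\le3$.

The cone $Y_2$ contains no three-dimensional linear space. Indeed, such a space of linear forms defines a projection $V\dashrightarrow\mathbb P^2$, which is dominant because $V$ is not a cone. By Bertini's theorem [11, Théorème 6.3], the preimage of a general line is reduced and irreducible. The centre of projection has codimension three, so it adds no component to the corresponding hyperplane section. Thus a general member of the space lies outside $Y_2$.

Take $Y=Y_1\cup Y_2$ and apply Lemma 5 to its components. ∎

We now fix data that serve for both theorems. Let $C_t$ be the conic $Q_t=0$ in Theorem 1, and the conic $x^2-ay^2=F(t)z^2$ in Theorem 2.

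We exclude a finite set of primes, including $2$ and, in Theorem 2, the divisors of $a$. We choose it so that for every other $p$:

- $F$ is absolutely irreducible modulo $p$, and $\rho(p)\le\frac12$;
- in Theorem 1, the forms $Q_i$ stay independent and have no common zero modulo $p$;
- if $m\ge4$, the geometric assertions of Lemma 9 hold over $\overline{\mathbb F}_p$, with $Y$ given by a fixed finite set of integral equations.

This is possible because all these statements hold in characteristic zero.

For each remaining prime define a homogeneous set $\Omega_p\subset Z_p$. In Theorem 1 put
$$\Omega_p=\{t\in Z_p:\chi(Q_t)\ne1\}.$$
In Theorem 2 put $\Omega_p=Z_p$ if $a$ is a non-residue modulo $p$, and $\Omega_p=\varnothing$ otherwise. If $t\bmod p\notin\Omega_p$, the reduction of $C_t$ has a smooth $\mathbb F_p$-point. By Hensel's lemma,
$$t\bmod p\notin\Omega_p\quad\Longrightarrow\quad C_t(\mathbb Q_p)\ne\varnothing.\tag{1}$$

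Put $g(p)=|\Omega_p|/p^m$. Lemma 3 gives $\rho(p)=p^{-1}+O(p^{-3/2})$. In Theorem 1 we have
$$1_{\Omega_p}(t)=\tfrac12\bigl(1_{Z_p}(t)-\chi(Q_t)+1_{\operatorname{rank}M(t)\le1}\bigr).\tag{2}$$
The second term has mean $O(p^{-2})$ by Lemma 8. So does the third, which is supported on the singular locus of $F$. Hence $g(p)=(2p)^{-1}+O(p^{-3/2})$. In Theorem 2 we use Mertens' theorem for progressions instead. In both cases
$$\sum_{p\le x}g(p)\ln p=\tfrac12\ln x+O(1).\tag{3}$$
Thus $g$ satisfies the hypothesis of Lemma 1(b), and $\Pi(z)\asymp(\ln z)^{-1/2}$.

There is an integral $t_0$ with $F(t_0)\ne0$ and $C_{t_0}(\mathbb Q)\ne\varnothing$. In Theorem 1, the conics through a given rational point form a hyperplane, on which $F$ does not vanish identically. In Theorem 2, take $t_0=F(t_1)t_1$ for any integral $t_1$ with $F(t_1)\ne0$; then $F(t_0)$ is a square.

Local solubility is an open condition on smooth conics. We may therefore take $W$ to be a power of the product of the excluded primes, so large that $C_t$ is soluble at every $p\mid W$ when $t\equiv t_0\pmod W$.

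We also fix a smooth non-zero function $w$ with $0\le w\le1$, supported in $|t|<1$ near a positive multiple of $t_0$. We make the support so small that $F(t)\ne0$ and $C_t(\mathbb R)\ne\varnothing$ on it. Put
$$\widetilde w(y)=\int_{\mathbb R^m} w(x)e(-x\cdot y)\,dx,\qquad X=(B/W)^m\,\widetilde w(0).$$

Given homogeneous sets $E_p\subset Z_p$ and a squarefree $d$ coprime to $W$, write
$$A(d)=\sum_{\substack{t\equiv t_0\ (\mathrm{mod}\ W)\\ t\bmod p\,\in E_p\ \text{for all }p\mid d}}w(t/B),\qquad\widehat E_d=\prod_{p\mid d}\widehat E_p.$$

**Lemma 10.** *We have*
$$A(d)=\Bigl(\frac BW\Bigr)^m\sum_{h\in\mathbb Z^m}\widehat E_d(h)\,e\Bigl(\frac{\overline d\,h\cdot t_0}W\Bigr)\widetilde w\Bigl(\frac{Bh}{Wd}\Bigr),\tag{4}$$
*where $d\overline d\equiv1\pmod W$. Moreover,*
$$\widehat E_p(h)\ll p^{-2}\quad(p\nmid h),\qquad\widehat E_p(h)\ll p^{-1}\quad(p\mid h).\tag{5}$$

*Proof.* Apply Poisson summation in each class modulo $Wd$ and use the Chinese remainder theorem. This multiplies the argument of $\widehat E_p$ by a unit modulo $p$, which has no effect because $E_p$ is homogeneous. We obtain (4).

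Let $f$ be invariant under $\mathbb F_p^*$, and let $p\nmid h$. Summing along lines through the origin, we find
$$p^m\widehat f(h)=f(0)+p\sum_{t\in\mathbb P(h^\perp)}f(t)-\sum_{t\in\mathbb P^{m-1}}f(t).\tag{6}$$
The form $F$ has $O(p^{m-2})$ projective zeros. Since it has no linear factor, $O(p^{m-3})$ of them lie on $h^\perp$. This proves (5). ∎

**Lemma 11.** *Take $E_p=\Omega_p$ and put $r_d=A(d)-g(d)X$. If $m=3$, then $r_d\ll d^{1+\varepsilon}$. If $m=4$ or $5$, then*
$$\sum_{d\le B^{31/20}}|r_d|\ll B^{m-1/10}.$$

*Proof.* The term $h=0$ of (4) equals $g(d)X$. Let $m=3$. We have $\sum_{h\ne0}|\widetilde w(\lambda h)|\ll\lambda^{-3}$ for all $\lambda>0$. Sorting the vectors $h$ by $j=\gcd(d,h)$ and using (5), we get
$$r_d\ll B^3d^{-2+\varepsilon}\sum_{j\mid d}j\Bigl(\frac d{Bj}\Bigr)^3\ll d^{1+\varepsilon}.$$

Now let $m\ge4$, and suppose that $h\bmod p\notin Y$. We estimate the transforms of the three terms of (2).

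- By (6) and Lemma 3, $\widehat Z_p(h)\ll p^{-5/2}$.
- By (6) and Lemma 8 with $n=m-1$ and $n=m$, the transform of $\chi(Q_t)$ equals $-p^{1-m}$.
- By Lemma 9(a), the transform of the last term is $O(p^{-3})$.

Hence $\widehat\Omega_p(h)\ll p^{-5/2}$. If also $m=5$ and $p\nmid G(h)$, Lemma 4 improves this to $O(p^{-3})$.

Divide the primitive vectors $h_0$ into classes as follows.

| Class | $\sigma$ | $\beta$ |
|---|---|---|
| $h_0\in Y$ | $2$ | $5/2$ |
| $h_0\notin Y$, and either $m=4$ or $G(h_0)=0$ | $5/2$ | $4$ |
| $h_0\notin Y$, $m=5$ and $G(h_0)\ne0$ | $3$ | $5$ |

Each class has $O(H^{\beta+\varepsilon})$ members with $|h_0|\le H$. For every member there is a non-zero integer $R\ll|h_0|^{O(1)}$ such that $\widehat\Omega_p(h_0)\ll p^{-\sigma}$ for $p\nmid R$. With (5) this gives, for $j\ge1$,
$$\widehat\Omega_d(jh_0)\ll j\,(d,jR)\,d^{-\sigma+\varepsilon}.$$

Consider the range $D/2<d\le D$, where $D\le B^{31/20}$. The terms of (4) with $|h|>H=DB^{\varepsilon-1}$ are negligible. Since $\sum_{d\le D}(d,n)\ll D|n|^\varepsilon$ for $n\ne0$, one class contributes to $\sum|r_d|$ at most
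$$\ll B^{m+\varepsilon}D^{1-\sigma}\sum_{j\le H}j(H/j)^{\beta}\ll B^{m+\varepsilon}D^{1-\sigma}(D/B)^\beta.$$
The total is
$$\ll B^{m+\varepsilon}\bigl(D^{3/2}B^{-5/2}+D^{5/2}B^{-4}+D^3B^{-5}\bigr)\ll B^{m-1/8+\varepsilon}.$$
Summation over dyadic $D$ finishes the proof. ∎

The next lemma takes us past $B^{3/2}$ when $m=3$. Put $\delta=\min(\delta_0/10,\,1/100)$. Fix a smooth function $U\ge0$, supported in $[\frac12,3]$, with $U\ge1$ on $[1,2]$.

**Lemma 12.** *Let $m=3$. Let $q\le B^\delta$ be squarefree and coprime to $W$, and suppose that $E_p=Z_p$ for all $p\nmid q$. Then, for $B^{3/2-2\delta}\le T\le B^{3/2+\delta}$,*
$$\sum_{(n,qW)=1}\mu^2(n)\,U\Bigl(\frac nT\Bigr)A(qn)=c_0X\prod_{p\mid q}\frac{\widehat E_p(0)}{1+\rho(p)}+O(B^{3-2\delta}).$$
*The constant $c_0>0$ and the implied constant do not depend on $q$, $T$ or the sets $E_p$.*

*Proof.* We insert (4). Put $H=B^{1/2+3\delta}$. Since $B|h|/(Wqn)\gg B^\delta|h|/H$, the terms with $|h|>H$ are negligible. We split the others into three groups.

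$1^\circ$. *The term $h=0$.* Since $\rho(p)=p^{-1}+O(p^{-3/2})$, the series
$$\sum_{(n,qW)=1}\mu^2(n)\rho(n)n^{-s}$$
equals $\zeta(s+1)$ times an Euler product that is holomorphic and $O(q^\varepsilon)$ for $\operatorname{Re}s\ge-\frac14$. Mellin inversion gives the stated main term, with
$$c_0=\frac{\varphi(W)}W\prod_{p\nmid W}(1+\rho(p))\Bigl(1-\frac1p\Bigr)\int_0^\infty U(x)\frac{dx}x.$$
The error is $O(B^{3+\varepsilon}T^{-1/4})$, which is admissible.

For $h\ne0$ write $b_h(n)=n^2\widehat Z_n(h)$. We use $|\widehat E_q(h)|\le1$ and expand the exponential in (4), as a function of $n$, in characters modulo $W$. The non-zero frequencies then contribute
$$\ll\frac{B^3}{T^2}\sum_{\psi\bmod W}\ \sum_{0<|h|\le H}|\Sigma(h,\psi)|,\tag{7}$$
where
$$\Sigma(h,\psi)=\sum_{(n,qW)=1}\mu^2(n)\psi(n)b_h(n)\Phi\Bigl(\frac nT\Bigr),\qquad\Phi(x)=\frac{U(x)}{x^2}\,\widetilde w\Bigl(\frac{Bh}{WqTx}\Bigr).$$
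As $\widetilde w$ is a Schwartz function, each derivative of $\Phi$ is bounded uniformly in all parameters.

$2^\circ$. *Special lines.* Call $h$ *general* if the line $h^\perp$ meets the curve $F=0$ in three distinct points on which the Galois group acts as $S_3$. Call it *special* otherwise.

For the generic line the group is $S_3$. It is transitive because the incidence variety is a $\mathbb P^1$-bundle over an irreducible curve, and an ordinary tangent supplies a transposition. Lemma 6, applied to $F(h_3y,\,h_3,\,-h_1y-h_2)$, shows that there are $O(H^{5/2+\varepsilon})$ special $h$.

By (5), $b_h(n)\ll n^\varepsilon\gcd(n,h)$, so $\Sigma(h,\psi)\ll TB^\varepsilon$. The special lines contribute to (7)
$$\ll B^{3+\varepsilon}H^{5/2}T^{-1}\ll B^{11/4+10\delta}\ll B^{3-2\delta}.$$

$3^\circ$. *General lines.* Write $h=jh_0$ with $j\ge1$ and $h_0$ primitive. Choose a reduced basis $u,v$ of the lattice $h^\perp\cap\mathbb Z^3$, so that $|u||v|\ll|h_0|$.

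Let $\Delta$ be the discriminant of the binary cubic form $F(xu+yv)$. It is homogeneous of degree six in each of $u$ and $v$. Hence $0<|\Delta|\ll H^6$. The form defines a non-normal cubic field $k$ whose discriminant divides $\Delta$. Let $\pi$ be the representation of Lemma 7.

Let $p\nmid Wj\Delta$, and let $\nu(p)$ be the number of roots of this binary form in $\mathbb P^1(\mathbb F_p)$. The $p$-th coefficient of $L(s,\pi)$ is $\nu(p)-1$. On the other hand, (6) and Lemma 3 give
$$b_h(p)=\nu(p)-1+O(p^{-1/2}).$$
Define $P(s)$ by
$$\sum_{(n,qW)=1}\frac{\mu^2(n)\psi(n)b_h(n)}{n^s}=L(s,\pi\otimes\psi)P(s).$$

Suppose that $\operatorname{Re}s\ge\frac12+\varepsilon$. The Euler factor of $P(s)$ is $1+O(p^{-1-\varepsilon})$ for $p\nmid qWj\Delta$. By (5), it is $O(p^{1/2})$ for $p\mid j$ and $O(1)$ at the other primes. So $P(s)$ is holomorphic in this half-plane, and $P(s)\ll j^{1/2}B^\varepsilon$.

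Express $\Sigma(h,\psi)$ by Mellin inversion and move the contour to $\operatorname{Re}s=\frac12+\varepsilon$. No pole is crossed, and Lemma 7 yields
$$\Sigma(h,\psi)\ll j^{1/2}B^\varepsilon T^{1/2}H^{3/2-6\delta_0}.$$
There are $O(H^3/j^3)$ vectors $h$ with a given $j$. The general lines therefore contribute to (7)
$$\ll B^{3+\varepsilon}T^{-3/2}H^{9/2-6\delta_0}\ll B^{3+17\delta-3\delta_0}\ll B^{3-2\delta}.$$
The lemma follows. ∎

## 4. Main theorems

We prove Theorems 1 and 2 together, writing $N(B)$ for the counting function of either.

$1^\circ$. *The upper bound.* We include Serre's argument for completeness. Let $p\nmid W$, let $t\bmod p\in\Omega_p$, and suppose that $p^2\nmid F(t)$. Over $\mathbb Z_p$ the conic takes the form
$$u_1x^2+u_2y^2+pu_3z^2=0,$$
where the $u_i$ are units and $-u_1u_2$ is a non-residue. It has no $p$-adic point.

The singular locus of $F$ has codimension at least two. So these $t$ occupy a proportion $g(p)+O(p^{-2})$ of the classes modulo $p^2$. Sift the cube $|t|\le B$ by these classes, using Lemma 1(a) with $z=B^{1/20}$. The remainders are $O(d^{2m}B^{m-1})$, and (3) gives $N(B)\ll B^m/\sqrt{\ln B}$.

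For the lower bound, we give the weight $w(t/B)$ to each $t\equiv t_0\pmod W$ and sift by the conditions $t\bmod p\in\Omega_p$. Suppose that $t$ is counted by $S(z)$ but $C_t(\mathbb Q)=\varnothing$. By (1) and the choice of $W$ and $w$, the conic is soluble at infinity, at all $p\mid W$ and at all $p<z$. Lemma 2 and (1) then provide primes with
$$z\le p_1<p_2,\qquad p_1p_2\mid F(t),\qquad\text{where }0<|F(t)|\ll B^3.\tag{8}$$

$2^\circ$. *The cases $m=4,5$.* Take $z=B^{61/40}$ and $D=B^{31/20}$. Then (8) is impossible for large $B$. Lemmas 1(b) and 11 give
$$N(B)\ge S(z)\gg\frac{B^m}{\sqrt{\ln B}}.$$

$3^\circ$. *The case $m=3$.* Let $0<\eta<\delta/5$ be a constant to be chosen, and put
$$D=B^{3/2-\eta},\qquad z=B^{3/2-2\eta},\qquad y=B^{5\eta}.$$
From now on $B$ is large in terms of $\eta$, and the implied constants do not depend on $\eta$.

Lemma 11 gives $\sum_{d\le D}|r_d|\le B^{3-\eta}$. Also $D=z^s$ with $s-1\ge2\eta/3$. By Lemma 1(b),
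$$S(z)\ge c_1\eta^{1/2}\frac{B^3}{\sqrt{\ln B}}.\tag{9}$$

Let $S'$ be the part of $S(z)$ that comes from conics without rational points. For such a conic, (8) shows that
$$z\le p_1\ll B^{3/2},\qquad\frac{|F(t)|}{p_1p_2}<y.$$
In particular, $F(t)$ has no prime factor in $[y,z)$. Define
$$\Omega_p'=\Omega_p\quad(p<y),\qquad\Omega_p'=Z_p\quad(p\ge y),\qquad g'(p)=|\Omega_p'|/p^3.$$
Then $t\bmod p\notin\Omega'_p$ for every $p<z$ with $p\nmid W$.

Cover the range of $p_1$ by $O(\eta\ln B)$ intervals $[T,2T]$ with $z\le T\ll B^{3/2}$. For each $T$ consider the pairs $(t,n)$ such that
$$t\equiv t_0\pmod W,\qquad\mu^2(n)=1,\qquad(n,W)=1,\qquad n\mid F(t).$$
Give such a pair the weight $w(t/B)U(n/T)$. At a prime $p\nmid W$, remove the pairs for which $p\mid n$ or $t\bmod p\in\Omega_p'$. Every pair $(t,p_1)$ arising from $S'$ survives at all $p<B^\delta$.

Let $q\le B^\delta$ be squarefree and coprime to $W$. We compute the weight of the pairs that are removed at every $p\mid q$. Fix $q_1=(n,q)$ and write $n=q_1n'$. The conditions become:

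- $(n',qW)=1$, and $n'$ is squarefree;
- $t\bmod p\in Z_p$ for $p\mid q_1n'$;
- $t\bmod p\in\Omega_p'$ for $p\mid q/q_1$.

Since $T/q_1\ge B^{3/2-2\delta}$, Lemma 12 applies with $T/q_1$ in place of $T$. Summing over $q_1\mid q$, we find that the weight equals
$$c_0Xg^*(q)+O(B^{3-2\delta+\varepsilon}),\qquad g^*(q)=\prod_{p\mid q}\frac{\rho(p)+g'(p)}{1+\rho(p)}.$$

Here
$$1-g^*(p)=\frac{1-g'(p)}{1+\rho(p)}\ge\frac{1-\rho(p)}{1+\rho(p)},$$
so the hypothesis of Lemma 1(a) holds with $K$ independent of $\eta$. Taking products over $p\nmid W$, we also have
$$\prod_{p<B^\delta}(1-g^*(p))=\prod_{p<B^\delta}\frac1{1+\rho(p)}\ \prod_{p<y}(1-g(p))\prod_{y\le p<B^\delta}(1-\rho(p))\ll\frac1{\ln B}\cdot\frac1{\sqrt{\eta\ln B}}\cdot\eta.$$

The remainders for $q\le B^\delta$ sum to $O(B^{3-\delta+\varepsilon})$. By Lemma 1(a), each $T$ therefore contributes $O\bigl(\eta^{1/2}B^3(\ln B)^{-3/2}\bigr)$ to $S'$. Summation over $T$ gives
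$$S'\le c_2\eta^{3/2}\frac{B^3}{\sqrt{\ln B}}.\tag{10}$$

The positive constants $c_1,c_2$ do not depend on $\eta$. Fix $\eta$ so small that $c_2\eta\le c_1/2$. From (9) and (10),
$$N(B)\ge S(z)-S'\ge\frac{c_1\eta^{1/2}}2\cdot\frac{B^3}{\sqrt{\ln B}}.$$
This establishes both theorems. ∎

**Remark.** In Theorem 1 we may take $t_0$ primitive. Since $0\in\Omega_p$, the vectors counted in the lower bound are then primitive, so the theorem also holds for points of $\mathbb P^{m-1}(\mathbb Q)$. We are also free to enlarge $W$ and to shrink the support of $w$. The lower bound thus persists when $t$ must be close to a given smooth soluble member at finitely many places.

## 5. Examples

$1^\circ$. The net
$$t_1(x^2+2yz)+t_2(y^2+2xz)+2t_3(xy-z^2)=0$$
has $F=2t_3^3-t_1^3-t_2^3$ and no base point. It has $\asymp B^3/\sqrt{\ln B}$ soluble members with $|t|\le B$.

$2^\circ$. The system
$$t_1x^2+t_2y^2+t_3z^2+t_4(x+y+z)^2=0$$
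has $F=t_1t_2t_3+t_4(t_1t_2+t_1t_3+t_2t_3)$. This form is linear in $t_4$ with coprime coefficients, hence absolutely irreducible. Thus $N(B)\asymp B^4/\sqrt{\ln B}$.

$3^\circ$. The system
$$t_1x^2+t_2y^2+t_3z^2+2t_4xy+2t_5yz=0$$
has $F=t_1t_2t_3-t_1t_5^2-t_3t_4^2$, which is linear in $t_2$ with coprime coefficients. Thus $N(B)\asymp B^5/\sqrt{\ln B}$.

$4^\circ$. Take $a=-1$ and $F=t_1^3+t_2^3+t_3^3$ in Theorem 2, with $t_0=(1,2,3)$. The number of triples of positive integers $t_i\le B$ for which $t_1^3+t_2^3+t_3^3$ is a sum of two squares has order $B^3/\sqrt{\ln B}$.
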